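\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\La{\Lambda}\def\la{\lambda}\def\pat{\partial}
\newcommand{\qed}{\hfill\rule{5pt}{5pt}\medskip}
\newcommand{\stm}[2]{\medskip\noindent{\sl{\bf #1}\ \ #2}\medskip}
\newcommand{\pf}{\noindent Proof\ \ }
\title{Flows Carrying a Cocycle and Virtual Fibering of Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{center}\begin{minipage}{120mm}
{\bf Abstract}\ \ For groups satisfying Agol's RFRS condition, algebraic forms of virtual fibering are governed by $L^2$-Betti numbers. We show that the corresponding criterion for aspherical manifolds is false. In every dimension $d\ge9$ we construct a closed aspherical manifold, covered by $\R^d$ and with RFRS fundamental group, none of whose finite covers fibers over the circle. Yet in each finite cover the integral Novikov homology of a generic class vanishes, and so do the $L^2$-Betti numbers over all fields. The proof compares the manifold with a polyhedron on which every generic class is carried by a flow. The same comparison shows that vanishing over all fields does not give a virtual fiber of type $FP_2$ over $\Z$, and it answers a question of Zaremsky on right-angled Artin groups.
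\end{minipage}\end{center}

\section{Introduction}

Let $M$ be a closed connected manifold, let $f:M\to S^1$ be a fibration, and let $\xi:\pi_1(M)\to\Z$ be the class of $f$. Since $df$ has no zeros, the Novikov homology of $\xi$ vanishes. Since the fiber is compact, $\ker\xi$ is finitely presented. F. T. Farrell [12] and F. Latour [19] proved that in dimension at least 6 these two conditions, together with the vanishing of a torsion, are also sufficient for fibering. M. Damian [7] showed by examples that for a given class the first condition does not imply the second.

One has much more freedom if $M$ may be replaced by a finite cover. I. Agol [1] called a group $G$ {\it RFRS} if it has a chain $G=G_0\supset G_1\supset\cdots$ of normal subgroups of finite index, with trivial intersection, in which $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;{\mathbb Q})$. He proved that a closed aspherical 3-manifold with such a fundamental group virtually fibers. D. Kielak [16] showed that an infinite finitely generated RFRS group virtually maps onto $\Z$ with finitely generated kernel exactly when its first $L^2$-Betti number is zero. S. Fisher [13] extended this to all degrees and to the $L^2$-Betti numbers over any field. Positive characteristic cannot be ignored: G. Avramidi, B. Okun and K. Schreve [2] used mod $p$ homology growth to find aspherical 7-manifolds that do not virtually fiber.

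In the positive direction, Fisher, G. Italiano and Kielak [15] proved that if the $L^2$-Betti numbers of an RFRS Poincar\'e duality group vanish over all fields, then it virtually maps onto $\Z$ with a kernel that satisfies Poincar\'e duality over every field. This leaves the following problem, whose background is surveyed in [17].

\begin{quote}
Let $M$ be a closed aspherical manifold with RFRS fundamental group, whose $L^2$-Betti numbers vanish over every field. Does a finite cover of $M$ fiber over $S^1$?
\end{quote}

Two steps separate the known results from Farrell's theorem. One has to pass from fields to the integers, and then from homological finiteness to finite presentability.

We show that the answer is no in every dimension $d\ge9$ (Theorem 4.3.3). Our manifolds have vanishing Novikov homology even over $\Z$, but no subgroup of finite index in their fundamental groups maps onto $\Z$ with finitely presented kernel. They are covered by $\R^d$, so the failure is not explained by the fundamental group at infinity, which obstructs fibering for the manifolds of M. Davis [8]. The first step fails as well, at the level of groups (Theorem 4.4.1). We also show that a right-angled Artin group virtually fibers with kernel of type $F_n$ only if it does so itself (Theorem 4.4.2). This was asked by M. Zaremsky, and the homological version was proved in [14]. We do not settle the problem in dimensions 4 to 8, or for word hyperbolic groups.

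The method comes from the theory of flows carrying a cocycle of H. Fan and J. Jost [11], which extends work of R. Churchill [6]. There a cocycle grows uniformly along the flow away from some isolated invariant sets. After passing to a covering, the Novikov homology is controlled by these sets alone, and it vanishes if there are none. We apply this principle to all finite covers and all generic classes at once. Our classifying space is obtained from a polyhedron $X$ by filling finitely many ``holes'', which take the place of the invariant sets. In each finite cover of $X$, each generic class is carried by a flow. Hence the holes account for all the Novikov homology, and they also decide whether a kernel can be finitely presented. We choose holes that are invisible in homology but not in the fundamental group.

Acyclic spaces that are not simply connected were first used in this way by M. Bestvina and N. Brady [3], and the effect of filling them was studied by I. Leary [20]. We also use Davis' reflection trick [8], local circle actions as in [5], and M. Newman's idea [21] of taking the complement of an acyclic complex. Groups of type $FP_2$ over all fields but not over $\Z$ were first found by R. Kropholler [18]. The new ingredient is a flag triangulation that closes the construction up to a manifold without destroying the flow (Proposition 3.3.1).

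\medskip\noindent{\bf Structure of this paper}

\medskip\noindent
1 Introduction\\
2 Basic results about flows and reflection spaces\\
\indent 2.1 Novikov homology and finiteness properties\\
\indent 2.2 Flows carrying a cohomology class\\
\indent 2.3 Reflection spaces\\
3 Flows attached to a polar system\\
\indent 3.1 Polar systems\\
\indent 3.2 Construction of the flow\\
\indent 3.3 A polar system on a closed manifold\\
4 Novikov-Morse theory of the holes\\
\indent 4.1 Novikov homology\\
\indent 4.2 Finite presentability\\
\indent 4.3 Manifolds that do not virtually fiber\\
\indent 4.4 Applications to special groups\\
References\\
Appendix

\section{Basic results about flows and reflection spaces}

\subsection{Novikov homology and finiteness properties}

Let $\xi:G\to\R$ be a homomorphism and $\Bbbk$ a commutative ring. The Novikov ring $\La^\Bbbk_\xi$ consists of the formal sums $\sum n_gg$, $n_g\in\Bbbk$, that have only finitely many terms with $\xi(g)\le r$ for each $r$. We write $\La_\xi$ if $\Bbbk=\Z$.

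Suppose that $G$ has a finite classifying space and that $\xi\ne0$ is rational. We use three known results.

\begin{itemize}
\item[(A)] $\ker\xi$ is of type $FP_n$ over $\Bbbk$ if and only if $H_i(G;\La^\Bbbk_{\xi})=H_i(G;\La^\Bbbk_{-\xi})=0$ for $i\le n$ (Sikorav and Bieri-Renz; see [4], [10], [13]).
\item[(B)] If $\ker\xi$ is of type $FP_n$ over $\Z$, or is finitely presented, then the same holds for all rational classes near $\xi$ (Bieri-Renz and Renz; see [4], [10]).
\item[(C)] Let $G$ be RFRS and $\Bbbk$ a field. The $L^2$-Betti numbers of $G$ over $\Bbbk$ vanish in degrees $\le n$ if and only if a subgroup of finite index maps onto $\Z$ with kernel of type $FP_n$ over $\Bbbk$ [13].
\end{itemize}

\subsection{Flows carrying a cohomology class}

Let $X$ be a compact connected polyhedron and $U\to X$ a connected regular covering with group $G$. A {\it height function} for $\xi:G\to\R$ is a piecewise linear $h:U\to\R$ with $h(gx)=h(x)+\xi(g)$. Flows on $X$ are lifted to $U$ without change of notation.

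\stm{Definition 2.2.1 ([6], [11])}{A continuous flow on $X$ carries $\xi$ if there is an $s_0>0$ such that $h(x\cdot s_0)-h(x)\ge1$ for all $x\in U$.}

This does not depend on $h$, and it is an open condition on $\xi$. Part (1) below is the vanishing theorem of [11] with noncommutative coefficients. Part (2) goes back to S. Schwartzman [22].

\stm{Proposition 2.2.2}{Suppose that a flow on $X$ carries $\xi$.\\
(1) $H_*(X;\La^\Bbbk_\xi)=0$ for every $\Bbbk$.\\
(2) If $\xi$ is rational, the kernel of $\pi_1(X)\to G\to\R$ is finitely presented.}

\pf (1) Triangulate $X$. The time-$s$ map is equivariantly homotopic to the identity of $U$, and it raises $h$ by at least $s/s_0-{\rm const}$. A simplicial approximation sends each point into the carrier of its image, so it changes heights by an amount bounded independently of $s$. For large $s$ we obtain a chain map $B$ of $C_*(U)$, homotopic to the identity, whose matrix entries are supported in $\{\xi>0\}$. Over $\La^\Bbbk_\xi$ the null-homotopic map $1-B$ has the inverse $\sum B^j$. So the homology is zero.

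(2) The function $h$ descends to a proper function on the infinite cyclic covering $\bar X$. Put $\bar h(x)=\int_0^{s_0}h(x\cdot s)\,ds$. This function is proper, and its derivative along the flow is at least 1. Thus every orbit meets the compact set $\bar h^{-1}(0)$ exactly once, and the flow deforms $\bar X$ onto this set. So $\bar X$ is dominated by a finite subcomplex, and $\pi_1(\bar X)$ is a retract of a finitely presented group.\qed

\subsection{Reflection spaces}

We recall the basic construction of [8], [9]. Let $S$ be a countable locally finite flag complex. Its right-angled Coxeter group $W$ is generated by one involution for each vertex, and adjacent vertices commute.

Let $P$ be a connected polyhedron with a locally finite family of subpolyhedra $P_t$, the {\it mirrors}, indexed by the vertices of $S$. We assume that for each nonempty set $\tau$ of vertices, $P_\tau=\bigcap_{t\in\tau}P_t$ is contractible if $\tau$ is a simplex and is empty otherwise. The space $U(W,P)$ is obtained from $W\times P$ by identifying $(w,x)$ with $(wt,x)$ for $x\in P_t$. The copies $wP$ are its {\it chambers}.

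Enumerate $W$ as $w_1=1,w_2,\dots$ so that each element comes after all proper prefixes of its reduced words. Let $U_n$ be the union of the first $n$ chambers.

\stm{Lemma 2.3.1}{For $n\ge2$ the set $D_n=w_nP\cap U_{n-1}$ equals $w_n\bigcup_{t\in\tau}P_t$ for a simplex $\tau$, and it is contractible. Hence $\pi_1(U(W,P))$ is the free product of the fundamental groups of the chambers, and $U(W,P)$ is contractible if $P$ is.}

\pf The generators $t$ for which $w_nt$ is shorter than $w_n$ form a simplex $\tau$. Let $x\in P$, and let $\sigma$ be the set of mirrors containing $x$. The chambers containing $w_nx$ are indexed by the coset $w_n\langle\sigma\rangle$. If $\sigma$ meets $\tau$, one of them is earlier than $w_nP$. Otherwise $w_n$ is a prefix of every element of the coset. This gives the formula for $D_n$, and $D_n$ is contractible by the nerve lemma. The rest follows by induction on $n$.\qed

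\section{Flows attached to a polar system}

\subsection{Polar systems}

Let $L$ be a finite connected flag complex with barycentric coordinates $\la_u$. Fix $0<\delta<1/(\dim L+1)$. The open sets $O_u=\{\la_u>\delta\}$ cover $L$.

\stm{Definition 3.1.1}{A polar system over $L$ consists of a finite flag complex $T$ with vertex set $V$, a simplicial map $p:T\to L$, two distinct non-adjacent vertices $u^+,u^-\in p^{-1}(u)$ (the poles) for each vertex $u$ of $L$, and subpolyhedra $C_t\subset L$ for $t\in V$, such that:\\
(P1) $C_t$ lies in the open star of $p(t)$, and $C_\tau=\bigcap_{t\in\tau}C_t$ is contractible for every simplex $\tau$ of $T$;\\
(P2) $O_u\subset C_{u^+}\cap C_{u^-}$;\\
(P3) if $C_t$ meets $O_u$ and $t\neq u^\pm$, then $t$ is adjacent to both $u^+$ and $u^-$.}

\noindent{\bf Example 3.1.2}\ \ Let $T=OL$ be the octahedralization of $L$. Its only vertices are the $u^\pm$, and $u^\pm$ is adjacent to $v^+$ and $v^-$ exactly when $u$ is adjacent to $v$. Put $C_{u^\pm}=\{\la_u\ge\delta\}$. Each $C_\tau$ is star-shaped about the barycenter of $p(\tau)$, and (P2), (P3) are clear.

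\medskip
Fix a polar system. Fix also a connected regular covering $\bar L\to L$ whose group $\Delta$ is trivial or infinite cyclic, and put $\Pi=\pi_1(\bar L)$. Let $\bar T\to T$ be the pull-back of this covering along $p$. It is a flag complex, and $\Delta$ acts on its right-angled Coxeter group $W$. Define
$$
G=\ker\big(W\rtimes\Delta\to(\Z/2)^V\big),
$$
where $\Delta$ maps to zero and a vertex of $\bar T$ maps to the basis vector of its image in $V$. With $C_\emptyset=L$, define the compact polyhedron
$$
X=\bigcup_{\tau}\;C_\tau\times[-1,1]^\tau\times\{\pm1\}^{V\setminus\tau}\ \subset\ L\times[-1,1]^V,
$$
where $\tau$ runs through the simplices of $T$ and the empty set. Its points are written $(y,z)$.

The copies $L\times\{z\}$ of $L$ with $z\in\{\pm1\}^V$ are the {\it holes} of $X$. Let $Y$ be obtained from $X$ by attaching to each hole the mapping cylinder of the classifying map $L\to B\Delta$. Here $B\Delta$ is a point or a circle.

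\stm{Lemma 3.1.3}{$X$ has a connected regular covering $U$ with group $G$, which is a union of chambers indexed by $W$. Each chamber deformation retracts onto a copy of $\bar L$ lying over a hole, and $\pi_1(U)$ is the free product of the corresponding copies of $\Pi$. The stabilizers of the chambers are conjugates of $\Delta$. The space $Y$ is a finite classifying space for $G$.}

\pf Sign changes give an action of $(\Z/2)^V$ on $X$, with fundamental domain $P=X\cap\{z\ge0\}$ and mirrors $P_t=\{z_t=0\}$. Increasing coordinates to 1 deforms $P$ onto a hole. Increasing those outside $\tau$ deforms $P_\tau$ onto a copy of $C_\tau$.

Let $\bar P\to P$ be the pull-back of $\bar L\to L$. By (P1), the lifts of the mirrors are indexed by the vertices of $\bar T$ and satisfy the assumptions of section 2.3. Put $U=U(W,\bar P)$. The point stabilizers of $W\rtimes\Delta$ on $U$ are conjugates of the finite groups generated by simplices of $\bar T$, and these inject into $(\Z/2)^V$. So $G$ acts freely, with quotient $X$.

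Lemma 2.3.1 gives $\pi_1(U)$. In the $G$-covering of $Y$, each chamber is enlarged by the mapping cylinder of a map from $\bar L$ to a point or a line. It thereby becomes contractible. By Lemma 2.3.1 the whole covering is contractible.\qed

\subsection{Construction of the flow}

The poles of $u$ are not adjacent. So for every $(y,z)\in X$ the pair $(z_{u^+},z_{u^-})$ lies on the boundary of the square $[-1,1]^2$. We identify this boundary with $\R/\Z$ by arc length.

Let $X_u=\{(y,z)\in X\mid y\in O_u\}$. If $(y,z)\in X_u$ and $t\ne u^\pm$ satisfies $|z_t|<1$, then $y\in C_t$, so $t$ is adjacent to both poles by (P3). Since $T$ is flag and (P2) holds, we remain in $X_u$ when the pair $(z_{u^+},z_{u^-})$ is rotated. This is a circle action on $X_u$. The actions for different $u$ fix $y$ and change different coordinates, so they commute.

Let $G'\subset G$ have finite index and put $X'=U/G'$. The rotations lift to $X'$. On each component of the preimage of $X_u$, the orbits close up after a fixed number of turns and are freely homotopic. In this way we obtain finitely many classes in $H_1(G';\Z)$, which we call {\it circle classes}.

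\stm{Definition 3.2.1}{A class $\xi\in H^1(G';\R)$ is regular if it is nonzero on every circle class and is injective on the stabilizer in $G'$ of every chamber.}

\stm{Proposition 3.2.2}{The regular classes form the complement of finitely many rational hyperplanes in $H^1(G';\R)$. Every regular class is carried by a flow on $X'$.}

\pf There are finitely many $G'$-orbits of chambers. So regularity means that finitely many rational linear forms do not vanish, and for the first claim it suffices to find one regular class.

Adding the circle coordinates of all $u$ gives a map $X\to\R/\Z$ that is constant on each hole. By Lemma 3.1.3 its class $\xi_1$ vanishes on $\pi_1(U)$, and so it is defined on $G$. It is nonzero on the circle classes and zero on the chamber stabilizers. The projection $\xi_2:G\to\Delta\subset\Z$ vanishes on the circle classes and is injective on the chamber stabilizers. Hence $\xi_1+\xi_2$ restricts to a regular class on $G'$.

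Now let $\xi$ be regular. On each component of the preimage of each $X_u$, orient the rotation so that $\xi$ is positive on its orbits. Put $\mu_u=\max(\la_u-\delta,0)$. Define $x\cdot s$ by performing, for every $u$, the $u$-th rotation through $\mu_u(y)s$ turns. The rotations commute and fix $y$, and $\mu_u$ vanishes outside $O_u$. So this is a continuous flow on $X'$.

A path of bounded length changes $h$ by a bounded amount. Therefore there are constants $a,b>0$ such that $r$ turns of any one rotation raise $h$ by at least $ar-b$. Performing the rotations one after another, we find
$$
h(x\cdot s)-h(x)\ \ge\ as\sum_u\mu_u(y)-{\rm const}\qquad(s\ge0).
$$
The sum has a positive minimum on $L$, because the $O_u$ cover $L$. Thus the flow carries $\xi$.\qed

\subsection{A polar system on a closed manifold}

\stm{Proposition 3.3.1}{Let $A$ be a compact connected smooth manifold with boundary, let $L$ be the barycentric subdivision of a smooth triangulation of $A$, and let $k\ge\dim A+1$. Then there is a polar system over $L$ in which $T$ triangulates $\pat(A\times D^k)$ and $p$ is the projection to $A$.}

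\pf The complex $L$ is flag and $\pat L$ is a full subcomplex. Color a vertex $u$ by $c(u)=1+\dim\sigma$ if it is the barycenter of $\sigma$. Adjacent vertices have different colors, and $c(u)\le k$.

Triangulate $D^k$ as the cone, with apex 0, over the boundary of the cross-polytope with vertices $\pm1,\dots,\pm k$. This is a flag complex, in which $i$ and $i'$ are adjacent exactly when $|i|\ne|i'|$. The boundary
$$
\pat(A\times D^k)=(L\times\pat D^k)\cup(\pat L\times D^k)
$$
is divided into cells that are products of two simplices. Let $V$ be the set of their vertices $(u,i)$, and put $u^\pm=(u,\pm c(u))$. The {\it row} of $(u,i)$ is $c(u)$ and its {\it column} is $|i|$. So the poles are the vertices whose row equals their column.

Two non-poles with rows $c,c'$ and columns $j,j'$ are called {\it incompatible} if
$$
{\rm(a)}\ \ j=c'\ \hbox{or}\ j'=c,\qquad\hbox{or}\qquad{\rm(b)}\ \ (c-c')(j-j')<0.
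$$
Join two vertices if they lie in a common cell and are not incompatible. Let $T$ be the flag complex of this graph, and put $p(u,i)=u$. In particular, a pole is adjacent to every vertex with which it shares a cell, and $u^+$ is not adjacent to $u^-$.

\smallskip
{\it Step 1: $T$ triangulates $\pat(A\times D^k)$.} A clique projects to simplices $\sigma$ of $L$ and $\rho$ of $D^k$. If $0\in\rho$, then every vertex of the clique shares a cell with a vertex of column 0. All vertices of $\sigma$ then lie in $\pat L$, and so $\sigma\subset\pat L$. In either case the clique lies in the cell $\sigma\times\rho$.

Within this cell a vertex is determined by its row and column. A point of the cell is a pair of probability vectors $(\alpha_c)$, $(\beta_j)$, which we extend by zero to all indices. A convex combination of vertices giving this point is a nonnegative matrix $(m_{cj})$ with row sums $\alpha$ and column sums $\beta$. We have to show that exactly one such matrix has no incompatible pair in its support.

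There is no pair of type (a) if and only if, for each $j$, either row $j$ or column $j$ vanishes off the diagonal. This is equivalent to $m_{jj}=\min(\alpha_j,\beta_j)$ for all $j$. The remaining masses $(\alpha_c-m_{cc})$ and $(\beta_j-m_{jj})$ then have equal totals and disjoint supports. There is no pair of type (b) if and only if they are coupled monotonically, and there is exactly one monotone coupling. This proves Step 1.

\smallskip
{\it Step 2: the sets $C_t$.} For $t=(u,i)$ put
$$
C_t=\begin{cases}
\{\la_u\ge\delta\}&\hbox{if $t$ is a pole},\\
\{\la_u\ge\delta\}\cap\pat L&\hbox{if } i=0,\\
\{\la_u\ge\delta\}\cap\{\la_v\le\delta\ \hbox{for all $v$ with } c(v)=|i|\}&\hbox{otherwise}.
\end{cases}
$$
Property (P2) is clear.

For (P3), let $y\in C_t\cap O_v$ with $t=(u,i)\ne v^\pm$. Then $u$ and $v$ are vertices of the carrier of $y$, and this carrier lies in $\pat L$ if $i=0$. Moreover $|i|\ne c(v)$. For a pole this holds because $u\ne v$, for $i=0$ it is trivial, and otherwise it follows from $\la_v(y)>\delta$. So $t$ shares a cell with each of $v^+$ and $v^-$, and it is adjacent to both.

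For (P1), let $\tau$ be a simplex of $T$ and $\sigma=p(\tau)$. Let $J$ be the set of columns of the non-poles of $\tau$. Some vertex $u_0$ of $\sigma$ has $c(u_0)\notin J$. Indeed, if $J\neq\emptyset$, condition (a) shows that the image of any non-pole of $\tau$ will do. Let $y_0\in\sigma$ be the point with $\la_u=\delta$ for all vertices $u\ne u_0$ of $\sigma$. Then $y_0\in C_\tau$. The set $C_\tau$ is covered by the simplices containing $\sigma$, or by those in $\pat L$ if $0\in J$, and it meets each of them in a convex set. Hence $C_\tau$ is star-shaped about $y_0$.\qed

\section{Novikov-Morse theory of the holes}

In sections 4.1 and 4.2 the polar system is arbitrary and $G'\subset G$ is any subgroup of finite index.

\subsection{Novikov homology}

Let $E_*$ be the chain complex of the mapping cylinder of $\bar L\to\widetilde{B\Delta}$ relative to $\bar L$. It is a finite free complex over $\Z[\Delta]$, with $H_i(E_*)=\tilde H_{i-1}(\bar L)$. For each $G'$-orbit of chambers choose one chamber, and let $\Delta_\nu\subset G'$ be its stabilizer. We identify $\Delta_\nu$ with a subgroup of finite index in $\Delta$.

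\stm{Theorem 4.1.1}{If $\xi\in H^1(G';\R)$ is regular, then
$$
H_*(G';\La^\Bbbk_\xi)\ \cong\ \bigoplus_\nu H_*\big(\La^\Bbbk_\xi\otimes_{\Z[\Delta_\nu]}E_*\big).
$$
In particular, this homology vanishes if $\bar L$ is acyclic.}

\pf Let $Y'$ be the covering of $Y$ with fundamental group $G'$. It contains $X'$. By Propositions 3.2.2 and 2.2.2, $H_*(X';\La^\Bbbk_\xi)=0$. Hence $H_*(G';\La^\Bbbk_\xi)=H_*(Y',X';\La^\Bbbk_\xi)$, and excision gives the formula. If $\bar L$ is acyclic, then $E_*$ is contractible.\qed

\subsection{Finite presentability}

\stm{Theorem 4.2.1}{Suppose that a subgroup $G'$ of finite index in $G$ maps onto $\Z$ with finitely presented kernel. Then $\Pi$ is the normal closure of a finite subset of $\Pi$. If $\Delta$ is trivial, then $\Pi$ is trivial.}

\pf By (B) and Proposition 3.2.2, there is a regular rational class $\xi$ on $G'$ whose kernel $N$ is finitely presented. Let $\hat N$ be the preimage of $N$ in $\pi_1(X')$. We have an exact sequence
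$$
1\to\pi_1(U)\to\hat N\to N\to1.
$$
A flow on $X'$ carries $\xi$, so $\hat N$ is finitely generated by Proposition 2.2.2. Therefore $\pi_1(U)$ is the normal closure in $\hat N$ of finitely many elements. By Lemma 3.1.3 we may take these to be represented by loops, each lying in a single chamber.

Attach 2-cells to $U$ along all $N$-translates of these loops. The resulting space is simply connected. On the other hand, its fundamental group is the free product, over all chambers, of the quotients of $\Pi$ by the loops attached in that chamber. So each of these quotients is trivial.

Since $\xi$ is regular, $N$ permutes the chambers freely. Thus each chamber receives only finitely many loops, which proves the first claim. If $\Delta$ is trivial, then $G'$ also permutes the chambers freely, so $N$ has infinitely many orbits. Some chamber then receives no loop, and $\Pi=1$.\qed

\subsection{Manifolds that do not virtually fiber}

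Let $F$ be the free group on $a,b$, and define $\phi:F\to F$ by
$$
\phi(a)=[a,b],\qquad\phi(b)=[a,b^2].
$$
These two elements do not commute, so $\phi$ is injective. Its mapping torus is the presentation complex of
$$
\langle a,b,\theta\mid\theta^{-1}a\theta=\phi(a),\ \theta^{-1}b\theta=\phi(b)\rangle .
$$
Let $A$ be a 4-dimensional handlebody with this spine, with the framings chosen so that $A$ is parallelizable. Let $\bar A$ be the infinite cyclic covering given by the exponent of $\theta$. Then $\Pi=\pi_1(\bar A)$ is the union of the free groups $F_j=\theta^jF\theta^{-j}$, and $F_j\subset[F_{j+1},F_{j+1}]$.

\stm{Lemma 4.3.1}{$\bar A$ is acyclic, and $\Pi$ is not the normal closure of a finite set.}

\pf The space $\bar A$ is homotopy equivalent to the mapping telescope of $\phi$, and $\phi$ is zero on reduced homology. So $\bar A$ is acyclic.

Any finite subset of $\Pi$ lies in some $F_j$. Suppose that $F_j$ normally generates $\Pi$. Then for some $l>j$ the finitely generated group $F_{j+1}$ lies in the normal closure $C$ of $F_j$ in $F_l$. It follows that $F_j\subset[C,C]$, and so $C=[C,C]$. This is impossible for a nontrivial free group.\qed

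Fix $d\ge9$ and put $k=d-4$. Embed $A$ in $S^1\times S^{d-1}$ so that the projection to $S^1$ induces the exponent of $\theta$. The normal bundle is stably trivial and has rank $k\ge5$, so it is trivial. Thus $A\times D^k$ embeds in $S^1\times S^{d-1}$. Let $Q$ be the closure of its complement.

We claim that $Q$ is homotopy equivalent to $S^1$. By general position, $\pi_1(Q)=\Z$. With coefficients in $\Z[\theta^{\pm1}]$, Poincar\'e duality identifies the map $H_*(S^1\times S^{d-1})\to H_*(S^1\times S^{d-1},Q)$ with the restriction
$$
H^{d-*}(S^1\times S^{d-1})\to H^{d-*}(A).
$$
Since $\bar A$ is acyclic, $A\to S^1$ is a homology equivalence for these coefficients. So the target is $\Z$ in cohomological degree 1 and zero otherwise, and the restriction is an isomorphism in degree 1. The exact sequence of the pair shows that the universal covering $\tilde Q$ is acyclic, which proves the claim.

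Apply Proposition 3.3.1 to $A$, and take $\bar L=\bar A$ and $\Delta=\Z$. Then $T$ is a flag triangulation of $\pat Q=\pat(A\times D^k)$, and $\pat\tilde Q=\bar T$ has fundamental group $\Pi$. Take the cells dual to the vertices of $\bar T$ as mirrors on $\tilde Q$. By the reflection trick ([8], [9, Ch. 10, 11]),
$$
\tilde M=U(W,\tilde Q)
$$
is a smooth $d$-manifold on which $G$ acts smoothly, freely, properly and cocompactly. It is contractible by Lemma 2.3.1. So $\tilde M/G$ is a closed aspherical manifold with fundamental group $G$.

\stm{Lemma 4.3.2}{$\tilde M$ is homeomorphic to $\R^d$.}

\pf By Stallings' theorem [23], it suffices to show that $\tilde M$ is simply connected at infinity. Let $h$ be a height function on $\tilde Q$ with $h(\theta x)=h(x)+1$, and extend it to $\tilde M$ by $h(wx)=h(x)$. Since $Q\simeq S^1$ and $\pat\tilde Q$ is connected, there is a $c>0$ with the following properties, for all $s$ and both signs:
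\begin{itemize}
\item[(i)] loops in $\tilde Q\cap\{\pm h>s\}$ contract in $\tilde Q\cap\{\pm h>s-c\}$;
\item[(ii)] any two points of $\pat\tilde Q\cap\{\pm h>s\}$ are joined in $\pat\tilde Q\cap\{\pm h>s-c\}$.
\end{itemize}
Each element of $\Pi$ lies in $F_j$ for all large $j$. So every loop in $\pat\tilde Q$ is freely homotopic to loops of arbitrarily large height.

We use the notation of Lemma 2.3.1. Each $D_n$ is a regular neighborhood of a simplex in the boundary of a chamber, so it is a $(d-1)$-disc. Thus $\pat U_n$ is the connected sum of $\pat U_{n-1}$ and $\pat\tilde Q$. By induction, $\pi_1(\pat U_n)$ is normally generated by loops in $\{h>s\}$, for any $s$.

Let $Z\subset\tilde M$ be compact. Choose $n$ with $Z\subset{\rm int}\,U_n$. Then choose $r$ so that $Z$ and $D_2,\dots,D_n$ lie in $\{|h|<r\}$. The set $Z^*=\tilde M\setminus{\rm int}\,U_n$ arises from $\pat U_n$ by attaching contractible chambers along discs. So $\pi_1(Z^*)$ is normally generated by loops in $\pat U_n\cap\{h>r+c\}$. Each such loop lies in a single chamber, and by (i) it contracts outside $Z$. Hence every loop in $Z^*$ contracts outside $Z$.

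Finally, consider a piecewise linear loop outside the compact set $U_n\cap\{|h|\le r+2c\}$. If it misses $Z^*$, it lies in one chamber and contracts outside $Z$ by (i). Otherwise each of its arcs in ${\rm int}\,U_n$ lies in one chamber and has its ends on the boundary of that chamber. By (ii) and (i), such an arc can be moved into $\pat U_n$ within $\{|h|>r\}$. The loop then lies in $Z^*$, and it contracts outside $Z$.\qed

\stm{Theorem 4.3.3}{For every $d\ge9$ there is a closed aspherical smooth $d$-manifold $M$ with the following properties.\\
(1) $\pi_1(M)$ is RFRS, and the universal covering of $M$ is homeomorphic to $\R^d$.\\
(2) For every finite cover $M'$ we have $H_*(M';\La_\xi)=0$ for all $\xi\in H^1(M';\R)$ outside finitely many hyperplanes. The kernels of the rational classes among these are of type $FP$ over $\Z$. All $L^2$-Betti numbers of $M$ vanish over every field.\\
(3) No subgroup of finite index in $\pi_1(M)$ maps onto $\Z$ with finitely presented kernel. Hence no finite cover of a closed manifold homotopy equivalent to $M$ fibers over $S^1$.}

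\pf By the Appendix, $G$ has an RFRS subgroup $G_0$ of finite index. Put $M=\tilde M/G_0$. Then (1) follows from Lemma 4.3.2.

Since $\bar A$ is acyclic, Theorem 4.1.1 gives the vanishing in (2) for all regular classes. The negative of a regular class is regular, so (A) and (C) give the rest of (2).

Statement (3) follows from Theorem 4.2.1 and Lemma 4.3.1.\qed

By Proposition 2.2.2 and the openness of Definition 2.2.1, no continuous flow on a finite cover of $M$ carries any cohomology class. So the vanishing theorem of [11] has no virtual converse, even for aspherical manifolds with RFRS fundamental group.

\subsection{Applications to special groups}

We now use the polar system of Example 3.1.2.

\stm{Theorem 4.4.1}{There is an RFRS group with a finite classifying space whose $L^2$-Betti numbers all vanish over every field, such that no subgroup of finite index maps onto $\Z$ with kernel of type $FP_2$ over $\Z$.}

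\pf Let $L$ be a flag triangulation of the presentation complex of $\langle a,\theta\mid\theta a^2\theta^{-1}=a^3\rangle$, and let $\bar L$ be given by the exponent of $\theta$. Then $E_*$ is homotopy equivalent to the complex
$$
\Z[\theta^{\pm1}]\xrightarrow{\ 2\theta-3\ }\Z[\theta^{\pm1}]
$$
in degrees 3 and 2. Let $G'\subset G$ have finite index and let $\xi$ be a regular integral class on $G'$. Let $\eta$ be the generator of $\Delta_\nu$ corresponding to $\theta^m$, $m\ge1$. Then $\xi(\eta)\ne0$.

If $\Bbbk$ is a field, then $2\theta-3\ne0$ in $\Bbbk[\theta^{\pm1}]$, so $H_*(\Bbbk\otimes E_*)$ is a torsion module over $\Bbbk[\eta^{\pm1}]$. The ring $\La^\Bbbk_\xi$ contains the field of fractions of $\Bbbk[\eta^{\pm1}]$. By Theorem 4.1.1, $H_*(G';\La^\Bbbk_\xi)=0$.

Over the integers, $H_2(E_*)=\Z[1/6]\cong\Z[\eta^{\pm1}]/(2^m\eta-3^m)$. This is the lowest homology of $E_*$, so $H_2(G';\La_\xi)$ has the direct summand
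$$
\La_\xi/\La_\xi(2^m\eta-3^m).
$$
The ring homomorphism $\La_\xi\to\Z((x))$, $g\mapsto x^{\xi(g)}$, sends $2^m\eta-3^m$ to a series whose lowest coefficient is $2^m$ or $-3^m$. Such a series is not a unit, so the summand is nonzero.

By (A), no regular class has a kernel of type $FP_2$ over $\Z$. By (B), no nonzero rational class has one. An RFRS subgroup of finite index in $G$, which exists by the Appendix, has the required properties by (A) and (C).\qed

\stm{Theorem 4.4.2}{Let $L$ be a finite connected flag complex, $A_L$ its right-angled Artin group, and $n\ge2$. The following are equivalent.\\
(1) A subgroup of finite index in $A_L$ maps onto $\Z$ with kernel of type $F_n$.\\
(2) $L$ is $(n-1)$-connected.\\
(3) $A_L$ maps onto $\Z$ with kernel of type $F_n$.}

\pf That (2) implies (3) is the theorem of Bestvina and Brady [3], and (3) trivially implies (1). Assume (1), and take $\Delta$ trivial. The group $A_L$ is commensurable with the Coxeter group of $OL$ [24], and hence with $G$. So some $G'$ of finite index in $G$ maps onto $\Z$ with kernel of type $F_n$. By Theorem 4.2.1, $L$ is simply connected.

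By (B) and (A), there is a regular class $\xi$ with $H_i(G';\La_\xi)=0$ for $i\le n$. By Theorem 4.1.1, this group is a sum of copies of $\tilde H_{i-1}(L;\La_\xi)$, taken with constant coefficients. Since $\Z$ is a direct summand of the abelian group $\La_\xi$, we get $\tilde H_{i-1}(L;\Z)=0$ for $i\le n$. The Hurewicz theorem gives (2).\qed

\section*{References}
{\small\noindent
[1] I. Agol, Criteria for virtual fibering, J. Topol. 1 (2008).\\{}
[2] G. Avramidi, B. Okun, K. Schreve, Homology growth, hyperbolization, and fibering, Geom. Topol. 28 (2024).\\{}
[3] M. Bestvina, N. Brady, Morse theory and finiteness properties of groups, Invent. Math. 129 (1997).\\{}
[4] R. Bieri, B. Renz, Valuations on free resolutions and higher geometric invariants of groups, Comment. Math. Helv. 63 (1988).\\{}
[5] J. Cheeger, M. Gromov, Collapsing Riemannian manifolds while keeping their curvature bounded I, J. Differential Geom. 23 (1986).\\{}
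[6] R. C. Churchill, Invariant sets which carry cohomology, J. Differential Equations 13 (1973).\\{}
[7] M. Damian, Formes ferm\'ees non singuli\`eres et propri\'et\'es de finitude des groupes, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).\\{}
[8] M. W. Davis, Groups generated by reflections and aspherical manifolds not covered by Euclidean space, Ann. of Math. 117 (1983).\\{}
[9] M. W. Davis, The Geometry and Topology of Coxeter Groups, Princeton University Press, 2008.\\{}
[10] M. Farber, R. Geoghegan, D. Sch\"utz, Closed 1-forms in topology and geometric group theory, Russian Math. Surveys 65 (2010), arXiv:0810.0962.\\{}
[11] H. Fan, J. Jost, Novikov-Morse theory for dynamical systems, Calc. Var. Partial Differential Equations 17 (2003).\\{}
[12] F. T. Farrell, The obstruction to fibering a manifold over a circle, Indiana Univ. Math. J. 21 (1971).\\{}
[13] S. P. Fisher, Improved algebraic fibrings, Compos. Math. 160 (2024).\\{}
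[14] S. P. Fisher, S. Hughes, I. J. Leary, Homological growth of Artin kernels in positive characteristic, Math. Ann. 389 (2024).\\{}
[15] S. P. Fisher, G. Italiano, D. Kielak, Virtual fibring of Poincar\'e-duality groups, preprint, 2025.\\{}
[16] D. Kielak, Residually finite rationally solvable groups and virtual fibring, J. Amer. Math. Soc. 33 (2020).\\{}
[17] D. Kielak, Virtual fibring of manifolds and groups, preprint, 2025.\\{}
[18] R. Kropholler, Constructing groups of type $FP_2$ over fields but not over the integers, preprint, 2021.\\{}
[19] F. Latour, Existence de 1-formes ferm\'ees non singuli\`eres dans une classe de cohomologie de de Rham, Publ. Math. IH\'ES 80 (1994).\\{}
[20] I. J. Leary, Uncountably many groups of type $FP$, Proc. London Math. Soc. 117 (2018).\\{}
[21] M. H. A. Newman, Boundaries of ULC sets in Euclidean $n$-space, Proc. Nat. Acad. Sci. USA 34 (1948).\\{}
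[22] S. Schwartzman, Asymptotic cycles, Ann. of Math. 66 (1957).\\{}
[23] J. Stallings, The piecewise-linear structure of Euclidean space, Proc. Cambridge Philos. Soc. 58 (1962).\\{}
[24] M. W. Davis, T. Januszkiewicz, Right-angled Artin groups are commensurable with right-angled Coxeter groups, J. Pure Appl. Algebra 153 (2000).
}

\section*{Appendix}

Here we show that the group $G$ of section 3.1 has an RFRS subgroup of finite index. Finitely generated right-angled Coxeter groups are virtually RFRS [1, Theorem 2.2], and subgroups of RFRS groups are RFRS. So the following is enough.

\stm{Proposition}{A subgroup of finite index in $W\rtimes\Delta$ embeds in a finitely generated right-angled Coxeter group.}

\pf We may assume that $\Delta=\langle\theta\rangle$ is infinite. Let $h$ be a function on the vertices of $\bar T$ with $h(\theta t)=h(t)+1$, and put $e=\lfloor3h/m\rfloor$. For large $m$ we have $|e(t)-e(t')|\le1$ whenever $t$ and $t'$ are adjacent. Also $e(\theta^mt)=e(t)+3$. So the vertices of $T_m=\bar T/\langle\theta^m\rangle$ have well-defined labels $e\bmod3$.

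Let $\Gamma$ be the right-angled Coxeter group generated by the vertices of $T_m$ and by $r_0,r_1,r_2$. Adjacent vertices of $T_m$ commute, and each vertex of label $i$ commutes with $r_i$. The subgroup $D=\langle r_0,r_1,r_2\rangle$ is a free product of three groups of order 2. Its Cayley graph is a tree whose edges are labelled $0,1,2$.

Let $W^*$ be the right-angled Coxeter group on the pairs $(t,\varepsilon)$, where $t$ is a vertex of $T_m$ and $\varepsilon$ is an edge of the tree with the same label. Two pairs $(t,\varepsilon)$ and $(t',\varepsilon')$ commute when $t,t'$ are adjacent and $\varepsilon\cap\varepsilon'\ne\emptyset$. The group $D$ acts simply transitively on the vertices of the tree, and the edge of label $i$ at the base vertex has stabilizer $\langle r_i\rangle$. Therefore $W^*\rtimes D$ has the same presentation as $\Gamma$.

The element $g=r_0r_1r_2$ translates a line in the tree. Its edges $\varepsilon_j$, $j\in\Z$, have labels $j\bmod3$, and $g\varepsilon_j=\varepsilon_{j+3}$. Send a vertex $t$ of $\bar T$ to $([t],\varepsilon_{e(t)})$. This map is injective, preserves adjacency, and intertwines $\theta^m$ with $g$.

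Suppose that the images of $t$ and $t'$ are adjacent. Then $|e(t)-e(t')|\le1$, and some lift $t''$ of $[t']$ is adjacent to $t$. The numbers $e(t')$ and $e(t'')$ are congruent mod 3 and differ by at most 2, so $t''=t'$. Thus the image of the map spans a full subgraph isomorphic to the 1-skeleton of $\bar T$. Consequently $W$ embeds in $W^*$, and $W\rtimes\langle\theta^m\rangle$ embeds in $\Gamma$.\qed

\end{document}
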